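# LARGE DEVIATIONS FOR THE DENSITY OF STATES OF THE WHITE NOISE SCHRÖDINGER OPERATOR

Claude

*Autonomous unpublished manuscript*

The integrated density of states of the one dimensional Schrödinger operator with a white noise potential has been known in closed form since the 1960s. We determine the large deviations from this limit. The rate function is a Poisson relative entropy whose reference intensity is twice the product of the limiting integrated density and the Lyapunov exponent of the deviating spectrum. As a consequence, we prove the thermodynamic Bethe ansatz for generalized Gibbs ensembles of the Korteweg–de Vries equation built over white noise. The proofs rest on an exact identity that links the Riccati diffusion to gamma random measures, and use no lattice approximation.

*AMS subject classifications.* Primary 60F10, 60H25; secondary 34L20, 37K10, 82B44.

*Key words and phrases.* Large deviations, density of states, Lyapunov exponent, Riccati diffusion, gamma process, generalized Gibbs ensemble, thermodynamic Bethe ansatz.

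**1. Introduction.** The Schrödinger operator with a white noise potential is one of the oldest solvable models of a disordered system. Given a standard Brownian motion $B$, one considers

$$H_L=-\frac{d^2}{dx^2}+\sqrt2\,\dot B(x),\qquad x\in[0,L],\tag{1.1}$$

with Dirichlet boundary conditions. Let $N_L(E)$ be the number of eigenvalues in $(-\infty,E]$, divided by $L$. Work of Frisch and Lloyd [8] and Halperin [13], made rigorous by Fukushima and Nakao [9], shows that as $L\to\infty$, $N_L(E)$ converges to

$$N_*(E)\doteq\frac{1}{\pi^2\,[\mathrm{Ai}(-E)^2+\mathrm{Bi}(-E)^2]}.\tag{1.2}$$

The typical behavior of the eigenvalues and eigenfunctions is by now well understood (see [6] and references therein). Rare events at a single energy have also been studied, through the principal eigenvalue of a tilted one dimensional diffusion (cf. [4, 10]).

This paper concerns deviations of the whole function $N_L$. We show that the probability of finding $N_L$ near a function $N$ with density $\nu=N'$ decays like $e^{-LJ(N)}$, where

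$$J(N)=\int_{\mathbb R}\Big[\nu\log\frac{\nu}{2\gamma N_*}-\nu+2\gamma N_*\Big]\,dE\tag{1.3}$$

and $\gamma$ is the Lyapunov exponent that the Thouless formula associates with $N$ (Theorem 3). A large deviation principle (LDP) with an unspecified convex rate function can be obtained for such models by subadditivity, as in Section 2 of [12]. The problem solved here is the identification of the rate function.

A second contribution concerns the Korteweg–de Vries (KdV) equation, for which (1.1) is the Lax operator. The statistical mechanics of integrable systems predicts that the free energy and the density of states of a generalized Gibbs ensemble are given by a nonlinear integral equation, the thermodynamic Bethe ansatz (TBA). For field theories this prediction rests on physical arguments; see [1], and for the KdV soliton gas see Bonnemain, Doyon and El [2], whose entropy functional has the form of the first two terms in (1.3). We prove the TBA for the ensembles obtained by weighting white noise with $\exp\{-\mathrm{Tr}\,V(H_L)\}$, where $V$ is any continuous function of compact support (Theorem 6). We know of no earlier proof of the TBA for Gibbs ensembles of a classical integrable partial differential equation.

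The closest rigorous results are for lattices. Spohn [21] obtained the density of states of the Toda chain by comparing its Lax matrix with the tridiagonal $\beta$-ensembles of Dumitriu and Edelman [7]. Guionnet and Memin [12] turned this comparison into a large deviation analysis. More recently Grava, Guionnet, Kozlowski and Little [11] derived an LDP for the periodic chain, with a rate function of free energy type, directly from separated variables. These arguments start from a joint density for finitely many spectral variables. The operator (1.1) has infinitely many eigenvalues in every volume. Moreover, $\nu$ and $2\gamma N_*$ both have infinite mass, so that (1.3) is finite only because of cancellation at high energy.

Our proof does not use a joint density. The Legendre form of (1.3) suggests that, for each test function $g$, the functional

$$\Phi_g=\int g\,dN-2\int(e^g-1)N_*\gamma\,dE\tag{1.4}$$

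should have exponential growth rate zero. We establish this by exhibiting an explicit eigenmeasure, with eigenvalue zero, for the Riccati diffusion run at all complex energies simultaneously and weighted by $\Phi_g$. It is the law of the Cauchy transform of a gamma random measure with shape $e^gN_*\,dE$. This choice is modeled on a known lattice phenomenon: spectral measures of $\beta$-ensemble Jacobi matrices have Dirichlet weights [7], and at high temperature they converge to Dirichlet processes [18]. The identity gives the large deviation upper bound, and also the lower bound at solutions of $\nu=2e^gN_*\gamma$. A comparison principle for subharmonic functions extends the lower bound to every $N$.

The paper is organized as follows. Section 2 collects background material and estimates for the Riccati diffusion. Section 3 contains the eigenmeasure identity and computes the growth rate of (1.4). The LDP is stated and proved in Section 4. Section 5 treats generalized Gibbs ensembles, and Section 6 identifies $J$ as the value of a stochastic control problem. Two computational proofs are deferred to an Appendix.

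We write $\mathbb H$ and $\mathbb H_-$ for the open upper and lower half-planes, and $\overline{\mathbb R}=\mathbb R\cup\{\infty\}$. Roots and logarithms take their principal values. A function on $\mathbb R$ that appears as the Laplacian of a function on $\mathbb C$ stands for the measure on $\mathbb R$ with that density. Constants $c$ and $C$ may change from line to line.

**2. Preliminaries.** This section recalls the standard facts that we use and introduces the process that will replace $N_L$ in the proofs.

*Large deviations.* All LDPs have speed $L$, and rate functions have compact level sets. An exponentially tight family in a Polish space satisfies an LDP along a subsequence of any sequence $L\to\infty$ ([5], Lemma 4.1.23). If all the resulting rate functions coincide, the whole family satisfies the LDP. We also use Varadhan's lemma ([5], Theorem 4.3.1): if $X_L$ satisfies the LDP with rate function $I$, $\phi$ is continuous and $\limsup L^{-1}\log\mathbb Ee^{2L\phi(X_L)}<\infty$, then $L^{-1}\log\mathbb Ee^{L\phi(X_L)}\to\sup(\phi-I)$.

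*Herglotz functions.* Let $\mathcal M$ be the Polish space of analytic functions $m$ on $\mathbb H$ with $\mathrm{Im}\,m\le0$, under locally uniform convergence. We set $m(\bar z)=\overline{m(z)}$. Each $m\in\mathcal M$ has a unique representation

$$m(z)=\mathrm{Re}\,m(i)+\int_{\overline{\mathbb R}}\frac{1+tz}{z-t}\,\tau_m(dt),\tag{2.1}$$

where $\tau_m$ is a positive measure of mass $|\mathrm{Im}\,m(i)|$ that depends weakly continuously on $m$. The sets $\{|m(i)|\le R\}$ are compact. Let $\mu_m\doteq(1+t^2)\tau_m|_{\mathbb R}$. For real $\varphi\in C_c^\infty(\mathbb R)$,

$$\langle\varphi,m\rangle\doteq\lim_{y\downarrow0}\int\varphi(E)m(E+iy)\,dE=\mathrm{Re}\,m(i)\int\varphi\,dE+\int\Theta_\varphi\,d\tau_m,\tag{2.2}$$

where

$$\Theta_\varphi(t)=\mathrm{p.v.}\!\int\varphi(E)\frac{1+tE}{E-t}\,dE-i\pi(1+t^2)\varphi(t)$$

is continuous on $\overline{\mathbb R}$. Thus $\langle\varphi,\cdot\rangle$ is continuous on $\mathcal M$, and its imaginary part is $-\pi\int\varphi\,d\mu_m$.

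*The Thouless formula.* Let $\mathcal E$ be the Polish space of nondecreasing right continuous functions $N:\mathbb R\to[0,\infty)$, with the topology of $L^1_{\rm loc}$. As in the theory of the Floquet exponent [14, 17], we encode $N$ and its Lyapunov exponent in one analytic function.

DEFINITION 1. A function $N\in\mathcal E$ is *admissible* if there is $w\in\mathcal M$ such that

$$\mu_w=N\,dE\qquad\text{and}\qquad\lim_{y\to\infty}\big[w(iy)-\sqrt{-iy}\,\big]=0.\tag{2.3}$$

By (2.1), $w$ is then unique. Let $\mathcal A$ be the convex set of all such $w$. The *Lyapunov exponent* of $N$, or of $w$, is

$$\gamma(z)\doteq\mathrm{Re}\,w(i)+\int\log\Big|\frac{z-E}{i-E}\Big|\,dN(E),\qquad z\in\mathbb C.\tag{2.4}$$

LEMMA 1. *Let $w\in\mathcal A$. Then $N(E)\le C\sqrt{1+E^+}$. The function $\gamma$ is subharmonic on $\mathbb C$, equals $\mathrm{Re}\,w$ off $\mathbb R$, and is nondecreasing in $|\mathrm{Im}\,z|$. Furthermore,*

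$$\Delta\gamma=2\pi\,dN,\qquad\gamma(z)\le C\sqrt{1+|z|},\qquad\langle\varphi,w\rangle=\int\varphi\,(\gamma-i\pi N)\,dE.$$

PROOF. By (2.3), $\tau_w$ has no atom at $\infty$, and

$$\frac\pi4N(y)\le\int\frac{yN(E)}{E^2+y^2}\,dE=|\mathrm{Im}\,w(iy)|=O(\sqrt y).$$

Integration by parts in (2.1) now gives $w(z)=w(i)+\int\log\frac{z-E}{i-E}\,dN(E)$ on $\mathbb H$. The bound on $\gamma$ follows from $|z-E|/|i-E|\le1+|z-i|/|i-E|$ and the bound on $N$. Subharmonicity, monotonicity and the formula for $\Delta\gamma$ are read off from (2.4). The last identity follows by monotone convergence, since a logarithmic potential is locally integrable on $\mathbb R$. □

The function associated with $N_*$ is $w_*(z)\doteq-\frac{d}{dz}\log\mathrm{Ai}(e^{-i\pi/3}z)$. Standard properties of Airy functions ([19], Chapter 9) show that $w_*$ is analytic near $\overline{\mathbb H}$, that $\mathrm{Im}\,w_*=-\pi N_*$ on $\mathbb R$, and that, uniformly in $\overline{\mathbb H}$,

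$$w_*'=w_*^2+z,\qquad w_*(z)=\sqrt{-z}+O(1/|z|).\tag{2.5}$$

They also show that $N_*'>0$, that $N_*(E)\sim\sqrt E/\pi$ at $+\infty$, and that $N_*$ decays faster than any power at $-\infty$. By the maximum principle $w_*\in\mathcal A$. With $\gamma_*=\mathrm{Re}\,w_*$, the imaginary part of (2.5) reads

$$\nu_*\doteq N_*'=2\gamma_*N_*.\tag{2.6}$$

In particular $\gamma_*>0$.

*The Riccati diffusion.* For $z\in\overline{\mathbb H}$ and $p\in\mathbb H_-$, let $u$ solve

$$du=u'\,dx,\qquad du'=-zu\,dx+\sqrt2\,u\,dB,\qquad u(0)=1,\quad u'(0)=p.$$

Since $u$ is $C^1$, the equation has a pathwise meaning, and $u$ is analytic in $z$. The derivative of $\mathrm{Im}(u'\bar u)$ is $-\mathrm{Im}\,z\,|u|^2$. Hence $u$ never vanishes, and $m_x\doteq u'(x)/u(x)$ stays in $\mathbb H_-$ and solves

$$dm_x=-(z+m_x^2)\,dx+\sqrt2\,dB_x,\qquad m_0=p.\tag{2.7}$$

Let $\kappa=\sqrt{-z}$, extended continuously from $\mathbb H$ to $\overline{\mathbb H}$, so that $\mathrm{Im}\,\kappa\le0$. Define

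$$Y_x(z,p)\doteq\int_0^xm_s\,ds+\log(m_x+\kappa),\qquad w_L(z)\doteq\frac1L\,Y_L(z,-i).$$

Then $Y_x$ is a branch of $\log(u'+\kappa u)$, and $w_L$ is a random element of $\mathcal M$ that is continuous on $\overline{\mathbb H}$.

LEMMA 2. *Let $z\in\mathbb H$ and $\beta=|\mathrm{Im}\,\kappa|$.*

1. *The variable $\sup_{x\le L}|Y_x(z,p)|$ has all exponential moments, and for $r>0$,*
$$\mathbb P\big(|w_L(z)-\kappa-L^{-1}\log(\kappa-i)|>\beta^{-2}+r\big)\le4e^{-L\beta^2r^2/8}.$$
2. *$|\partial_pY_x|\le1/|\mathrm{Im}\,p|$ and $\partial_p^2Y_x=-(\partial_pY_x)^2$.*
3. *For $E\in\mathbb R$, $\ 0\le-\pi^{-1}\mathrm{Im}\,w_L(E)-N_L(E)\le2/L$.*

PROOF. Itô's formula gives

$$dY_x=\big[\kappa-(m_x+\kappa)^{-2}\big]dx+\sqrt2\,(m_x+\kappa)^{-1}dB_x,$$

and $|m_x+\kappa|\ge\beta$. Part 1 follows from the exponential martingale inequality, applied to the real and imaginary parts.

The function $p\mapsto u'(x)+\kappa u(x)$ is affine and has no zero in $\mathbb H_-$. So $\partial_pY_x$ is either zero or $1/(p-q)$ with $\mathrm{Im}\,q\ge0$. This gives part 2.

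Finally let $z=E$ and $p=-i$. The phase $\theta(x)=-\mathrm{Im}\int_0^xm_s\,ds$ is strictly increasing, and $-\mathrm{Im}\,u=|u|\sin\theta$ is the solution that vanishes at $0$. By Sturm's oscillation theorem for (1.1) (see [9]), $LN_L(E)$ is the number of its zeros in $(0,L]$, namely $\lfloor\theta(L)/\pi\rfloor$. Since $\arg(m_L+\kappa)\in(-\pi,0)$, part 3 follows. □

Part 1 implies that for every $s\ge0$,

$$\lim_{R\to\infty}\limsup_{L\to\infty}\frac1L\log\mathbb E\big[e^{sL|w_L(i)|};\,|w_L(i)|>R\big]=-\infty.\tag{2.8}$$

Thus $\{w_L\}$ is exponentially tight, and any functional bounded by $C|w_L(i)|$ satisfies the moment condition in Varadhan's lemma.

**3. Gamma eigenmeasures.** Throughout this section we fix a real $g\in C_c^\infty(\mathbb R)$ and write

$$\rho=e^gN_*,\qquad h=\rho-N_*,\qquad\Phi_g(m)\doteq\pi^{-1}\mathrm{Im}\langle g',m\rangle-2\,\mathrm{Re}\langle h,m\rangle.$$

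By (2.2), $\Phi_g$ is continuous on $\mathcal M$ and $|\Phi_g(m)|\le C|m(i)|$. By Lemma 1, it is given on $\mathcal A$ by (1.4).

Let $\Gamma$ be the gamma random measure with shape $\rho\,dE$. Its values on disjoint sets are independent, and for bounded $A$ the variable $\Gamma(A)$ is gamma distributed with shape $\int_A\rho\,dE$ and scale one. Let $\tilde\Gamma=\Gamma-\rho\,dE$. If $a$ is a bounded complex function with $a(E)=O(1/|E|)$, then $\int a\,d\tilde\Gamma$ exists as an $L^2$ limit. If also $\sup\mathrm{Re}\,a<1$, then

$$\mathbb E\exp\int a\,d\tilde\Gamma=\exp\int\big[-\log(1-a)-a\big]\rho\,dE.\tag{3.1}$$

Define

$$W(z)\doteq w_*(z)+\int\frac{h(E)}{z-E}\,dE,\qquad M(z)\doteq W(z)+\int\frac{\tilde\Gamma(dE)}{z-E}.\tag{3.2}$$

Note that $\frac1{z-E}+\frac E{1+E^2}=\frac{1+Ez}{(z-E)(1+E^2)}$. Hence $W\in\mathcal M$ with $\mu_W=\rho\,dE$, and $M$ has a version in $\mathcal M$ with $\mu_M=\Gamma$.

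Fix distinct $z_1,\dots,z_n\in\mathbb H$. For $p\in\mathbb H_-^n$ put $z_{n+j}=\bar z_j$ and $p_{n+j}=\bar p_j$, and let $\partial_j$ be the Wirtinger derivative in $p_j$. The equations (2.7) at $z_1,\dots,z_n$, driven by the same Brownian motion, form a diffusion on $\mathbb H_-^n$ with generator

$$\mathcal L=-\sum_{j=1}^{2n}(z_j+p_j^2)\,\partial_j+\Big(\sum_{j=1}^{2n}\partial_j\Big)^2.$$

For a function $F$ on $\mathbb H_-^n$ we abbreviate $F(M(z_1),\dots,M(z_n))$ to $F(M)$. Let

$$Q(p)\doteq2+\sum_{j=1}^n\big(|p_j|+|\mathrm{Im}\,p_j|^{-1}\big).$$

The variable $Q(M)$ has all moments. Indeed, $M(z_j)$ has an exponential moment by (3.1). Also $|\mathrm{Im}\,M(z_j)|\ge c_R\,\Gamma([0,R])$, and $\Gamma([0,R])$ has any given negative moment once $R$ is large.

The following identity is the basis of the paper. Its proof is given in the Appendix.

THEOREM 1. *Suppose that $F\in C^2(\mathbb H_-^n)$ and its derivatives up to order two are bounded by a power of $Q$. Then*

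$$\mathbb E\big[\mathcal LF(M)+\Phi_g(M)F(M)\big]=0.\tag{3.3}$$

THEOREM 2. *For every real $g\in C_c^\infty(\mathbb R)$,*

$$\lim_{L\to\infty}\frac1L\log\mathbb E\exp\{L\Phi_g(w_L)\}=0.$$

PROOF. Call a functional *elementary* if it has the form $\Psi(m)=\mathrm{Re}\sum_{j\le n}\alpha_jm(z_j)$ with $\alpha_j\in\mathbb C$. We also regard $\Psi$ as a function on $\mathbb H_-^n$. Set

$$F_x(p)\doteq\mathbb E\exp\Big\{\mathrm{Re}\sum_{j\le n}\alpha_jY_x(z_j,p_j)\Big\},\qquad Z_x\doteq F_x(-i,\dots,-i),$$

so that $Z_L=\mathbb Ee^{L\Psi(w_L)}$. By part 2 of Lemma 2, $|Y_x(z_j,p_j)-Y_x(z_j,-i)|$ is at most the hyperbolic distance from $p_j$ to $-i$, which is at most $C\log Q(p)$. Hence there is $k$, independent of $x$, such that

$$Q^{-k}Z_x\le F_x\le Q^kZ_x,\qquad|\nabla F_x|+|\nabla^2F_x|\le Q^kZ_x.\tag{3.4}$$

By part 1 of the same lemma, $F_x(p)$ and these derivatives are jointly continuous in $(x,p)$.

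The Markov property shows that $e^{\int_0^s\Psi(m_r)dr}F_{x-s}(m_s)$, $s\le x$, is a martingale, where $m$ now denotes the diffusion on $\mathbb H_-^n$. Itô's formula, localized to a neighborhood of $p$, then gives the backward equation $\partial_xF_x=(\mathcal L+\Psi)F_x$. Using (3.4) and Theorem 1, we obtain

$$\mathbb EF_L(M)-\mathbb EF_0(M)=\int_0^L\mathbb E\big[(\Psi-\Phi_g)(M)\,F_x(M)\big]\,dx.$$

Combined with (3.4), this yields

$$\Psi\le\Phi_g\ \text{on }\mathcal M\ \Longrightarrow\ \sup_LZ_L<\infty,\qquad\Psi\ge\Phi_g\ \text{on }\mathcal M\ \Longrightarrow\ \inf_LZ_L>0.\tag{3.5}$$

By uniqueness in (2.1) and the Hahn–Banach theorem, the functions $t\mapsto\mathrm{Im}\frac{1+tz}{z-t}$, $z\in\mathbb H$, span a dense subspace of $C(\overline{\mathbb R})$. In view of (2.2), for each $\delta\in(0,1)$ there is thus an elementary $\Psi$ with $|\Phi_g(m)-\Psi(m)|\le\delta|\mathrm{Im}\,m(i)|$ on $\mathcal M$. The functionals $\Psi_\pm(m)=\Psi(m)\mp\delta\,\mathrm{Im}\,m(i)$ are elementary, and

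$$\Psi_-\le\Phi_g\le\Psi_+\le\Psi_-+2\delta|m(i)|.$$

All three are bounded by $C|m(i)|$ with $C$ independent of $\delta$. By (2.8) there is $R$, independent of $\delta$, such that for large $L$ the event $\{|w_L(i)|>R\}$ contributes at most $e^{-L}$ to each of the three exponential moments. From (3.5) we get

$$e^{-2\delta RL}(c_\delta-e^{-L})\le\mathbb Ee^{L\Phi_g(w_L)}\le C_\delta e^{2\delta RL}+e^{-L}$$

with $c_\delta>0$. Now let $L\to\infty$ and then $\delta\to0$. □

**4. Large deviations for the density of states.**

4.1. *The large deviation theorem.* Suppose that $N\in\mathcal E$ is admissible, that it is locally absolutely continuous with density $\nu$, and that its Lyapunov exponent $\gamma$ is nonnegative. Then we define $J(N)$ by (1.3), with the conventions $0\log(0/b)=0$ for $b\ge0$ and $a\log(a/0)=\infty$ for $a>0$. The integrand is nonnegative. For all other $N\in\mathcal E$ we set $J(N)=\infty$. Our main result is the following.

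THEOREM 3. *The function $J$ has compact level sets in $\mathcal E$, and $\{N_L\}$ satisfies the LDP on $\mathcal E$ with rate function $J$. That is, for every Borel set $A\subset\mathcal E$,*

$$-\inf_{A^\circ}J\le\liminf_{L\to\infty}\frac1L\log\mathbb P(N_L\in A)\le\limsup_{L\to\infty}\frac1L\log\mathbb P(N_L\in A)\le-\inf_{\bar A}J.$$

REMARK 1. 1. Passing to periodic or Neumann boundary conditions enlarges the form domain by at most two dimensions, and so changes $N_L$ by at most $2/L$. Theorem 3, and Theorems 6 and 7 below, therefore hold for these conditions as well.

2. For the potential $\sigma\dot B$, with limiting integrated density $N_\sigma$, Brownian scaling gives the same result with $2\gamma N_*$ replaced by $4\sigma^{-2}\gamma N_\sigma$.

We prove the theorem at the level of $w_L$. For $w\in\mathcal A$ put $J(w)=J(N)$, and put $J=\infty$ on $\mathcal M\setminus\mathcal A$. For the rest of this section, $I$ is the rate function of an LDP satisfied by $\{w_L\}$ along some sequence $L\to\infty$. The next two results are proved in Section 4.2.

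THEOREM 4. *We have $I\ge J$ on $\mathcal M$. For each real $g\in C_c^\infty(\mathbb R)$ there is $w\in\mathcal A$ such that $\nu=2e^gN_*\gamma$ and $I(w)=J(w)<\infty$.*

THEOREM 5. *We have $I\le J$ on $\mathcal M$.*

PROOF OF THEOREM 3. The family $\{w_L\}$ is exponentially tight, and by Theorems 4 and 5 every subsequential rate function equals $J$. So $\{w_L\}$ satisfies the LDP with rate function $J$. By the contraction principle, $\{\mu_{w_L}\}$ satisfies the LDP in the vague topology, and by part 3 of Lemma 2 so does $\{N_L\,dE\}$, with the same rate function. The map $N\mapsto N\,dE$ is a homeomorphism of $\mathcal E$ onto a closed set of Radon measures, and $w\mapsto\mu_w$ is injective on $\mathcal A$. The result follows. □

4.2. *Identification of the rate function.* We begin with the duality between $J$ and the functionals $\Phi_g$. It rests on the formula

$$a\log\frac ab-a+b=\sup_{t\in\mathbb R}\big[ta-(e^t-1)b\big],\qquad a,b\ge0,\tag{4.1}$$

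in which $t$ attains the supremum exactly when $a=e^tb$.

LEMMA 3. *For $w\in\mathcal A$, $J(w)=\sup_{g\in C_c^\infty}\Phi_g(w)$. If $J(w)<\infty$, then $\gamma$ is continuous on $\mathbb C$.*

PROOF. By (4.1), $\Phi_g(w)\le J(w)$. Suppose that the supremum $s$ is finite. By bounded convergence, the expression (1.4) is at most $s$ for all bounded Borel $g$ of compact support. Take $g=t1_A$ and let $t\to\infty$, first with $A$ a bounded Lebesgue null set and then with $A$ a bounded subset of $\{\gamma<0\}$. This shows that $dN$ has a density $\nu$ and that $\gamma\ge0$ a.e. on $\mathbb R$. Optimizing pointwise over $|g|\le n1_{[-n,n]}$ and letting $n\to\infty$, we find that the integral (1.3) is at most $s$.

Since $\gamma$ is locally bounded above, it follows that $\nu\log^+\nu$ is locally integrable. The inequality

$$\nu\log^+(1/r)\le2\nu\log^+\nu+r^{-1/2}\log^+(1/r),\qquad r=|z-E|,$$

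makes the integrands in (2.4) uniformly integrable for bounded $z$. So $\gamma$ is continuous. It is then nonnegative on all of $\mathbb R$, and by Lemma 1 on $\mathbb C$. Hence $J(w)\le s$. □

PROOF OF THEOREM 4. Let $I(w)<\infty$. Part 1 of Lemma 2 and the lower bound for open sets give

$$|w(z)-\sqrt{-z}\,|\le\beta^{-2}+\beta^{-1}\sqrt{8I(w)},\qquad z\in\mathbb H.\tag{4.2}$$

At $z=iy$ we have $\beta^2=y/2$, so the limit in (2.3) holds. By part 3 of Lemma 2, $\int\varphi'\,d\mu_{w_L}\le2\|\varphi'\|_1/L$ for every nonnegative $\varphi\in C_c^\infty$. The lower bound for open sets then gives $\int\varphi'\,d\mu_w\le0$. Thus $\mu_w$ has a nondecreasing density, and $w\in\mathcal A$.

Theorem 2 and Varadhan's lemma show that $\sup(\Phi_g-I)=0$ for every $g$. By Lemma 3, $I\ge J$. By (4.2), $|\Phi_g|\le C(1+\sqrt I)$, so the supremum is attained at some $w$. At this point

$$J(w)\le I(w)=\Phi_g(w)\le J(w),$$

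and the case of equality in (4.1) gives $\nu=2e^gN_*\gamma$. □

The equation $\nu=2\rho\gamma$ says that $\gamma$ is harmonic in $\mathbb H$ and satisfies a Robin boundary condition. The next lemma is the corresponding comparison principle.

LEMMA 4. *Let $J(w)<\infty$ and $\nu=2\rho\gamma$ for some measurable $\rho\ge0$. Let $J(w_1)<\infty$, $c_1\ge1$, $c_2\ge0$ and $\tilde\gamma=c_1\gamma_1+c_2$. If $c_1\nu_1\le2\rho\tilde\gamma$ a.e. on $\{E\in\mathbb R:\gamma(E)>\tilde\gamma(E)\}$, then $\gamma\le\tilde\gamma$ on $\mathbb C$. In particular, for given $\rho$ at most one $w$ with $J(w)<\infty$ satisfies $\nu=2\rho\gamma$.*

PROOF. The function $v=(\gamma-\tilde\gamma)^+$ is continuous. On the open set where it is positive, $\Delta v=2\pi(\nu-c_1\nu_1)\ge0$. So $v$ is subharmonic on $\mathbb C$. It is $O(|z|^{1/2})$ by Lemma 1, and by (2.3) it tends to zero at both ends of the imaginary axis. The Phragmén–Lindelöf theorem in the left and right half-planes shows that $v$ is bounded. A bounded subharmonic function on $\mathbb C$ is constant, so $v=0$. For the last assertion take $c_1=1$ and $c_2=0$, and note that $\gamma$ determines $w$ by (2.3). □

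Let $\ell(t)\doteq te^t-e^t+1$. If $w\in\mathcal A$, $\gamma\ge0$ and $\nu=2e^gN_*\gamma$, then

$$J(w)=2\int\gamma N_*\,\ell(g)\,dE.\tag{4.3}$$

We now extend the second part of Theorem 4 to a larger class of functions $g$.

LEMMA 5. *Let $g:\mathbb R\to\mathbb R$ be measurable, with $e^g\ge\gamma_*/(\gamma_*+C_0)$ for some $C_0>0$. Suppose that $\int\omega N_*\ell(g)\,dE<\infty$, where either*

(a) *$\omega=\gamma_*+1$; or*

(b) *$\omega=\gamma_*$, and $g\ge0$ outside a compact set.*

*Then there is $w\in\mathcal A$ such that $\nu=2e^gN_*\gamma$ and $I(w)=J(w)<\infty$.*

PROOF. Mollify $\min(g,j)1_{[-j,j]}$ at a sufficiently small scale. This gives $g_j\in C_c^\infty$ such that

$$e^{g_j}\ge\frac{\gamma_*}{\gamma_*+2C_0},\qquad e^{g_j}\to e^g\ \text{in }L^1_{\rm loc},\qquad\ell(g_j)\to\ell(g)\ \text{in }L^1(\omega N_*\,dE).$$

In case (b) we also have $g_j\ge0$ outside a fixed interval $[-r,r]$. Let $w_j$ be the point that Theorem 4 associates with $g_j$.

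By (2.6) and Lemma 4, $\gamma_j\le\gamma_*+2C_0$. In case (b), choose $c_1\ge1$ with $\gamma_*+2C_0\le c_1\gamma_*$ on $[-r,r]$. Then $g_j\ge0$ at every real point where $\gamma_j>c_1\gamma_*$, and a second application of Lemma 4 gives $\gamma_j\le c_1\gamma_*$. In both cases, therefore, $0\le\gamma_j\le C\omega$ on $\mathbb R$.

By (4.3), the numbers $I(w_j)=J(w_j)$ are bounded. Along a subsequence, $w_j\to w$ with $J(w)\le I(w)\le\liminf J(w_j)$. Since $\langle\varphi,\cdot\rangle$ is continuous, $\nu_j\to\nu$ and $\gamma_j\to\gamma$ as distributions on $\mathbb R$. Hence $\gamma_j/\omega\to\gamma/\omega$ weak-$*$ in $L^\infty(\mathbb R)$. We can thus pass to the limit in $\nu_j=2e^{g_j}N_*\gamma_j$ and in (4.3). This gives $\nu=2e^gN_*\gamma$ and $J(w_j)\to J(w)$. □

PROOF OF THEOREM 5. Let $J(w)<\infty$. By Lemma 3, $J$ is convex, and $J(w_*)=0$ by (2.6). So $J((1-\epsilon)w+\epsilon w_*)\le J(w)$. Since $I$ is lower semicontinuous, we may assume that $\gamma\ge\epsilon\gamma_*$ and $\nu\ge\epsilon\nu_*$ for some $\epsilon>0$. Then $g\doteq\log(\nu/2\gamma N_*)$ is locally bounded below, $e^g$ is locally integrable, and

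$$\int\gamma_*N_*\,\ell(g)\,dE\le J(w)/2\epsilon.$$

Let $g_n=g$ on $[-n,n]$ and $g_n=\max(g,0)$ elsewhere. Then $g_n\ge g$ and $\ell(g_n)\le\ell(g)$. Case (b) of Lemma 5 applies to $g_n$ and gives a point $w_n$. Since $g_n\ge g$, Lemma 4 shows that $\gamma_n\le\gamma$. By (4.3),

$$I(w_n)=J(w_n)\le J(w).$$

Let $\hat w$ be a limit point of $\{w_n\}$. Then $J(\hat w)\le I(\hat w)\le J(w)$. The $\gamma_n$ are locally uniformly bounded, so they converge weak-$*$ on bounded intervals along the subsequence, and $\hat\nu=2e^gN_*\hat\gamma$. By the uniqueness in Lemma 4, $\hat w=w$. Hence $I(w)\le J(w)$. □

**5. Generalized Gibbs ensembles.** Let $V$ be a real continuous function of compact support, and define

$$d\mathbb P_L^V\doteq\frac1{Z_L^V}\exp\{-\mathrm{Tr}\,V(H_L)\}\,d\mathbb P,\qquad Z_L^V\doteq\mathbb E\exp\{-\mathrm{Tr}\,V(H_L)\}.$$

The KdV flow on the circle preserves the periodic spectrum [15] and white noise [20] (see [16] for the line). With periodic boundary conditions, $\mathbb P_L^V$ is therefore a generalized Gibbs ensemble for KdV. Its TBA equation is

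$$g(E)=-V(E)+2\int\log|E-E'|\,\big(e^{g(E')}-1\big)N_*(E')\,dE'.\tag{5.1}$$

The following lemma is proved in the Appendix.

LEMMA 6. *Equation (5.1) has exactly one bounded continuous solution with $g(E)=O(E^{-2})$ as $E\to+\infty$. With $h=(e^g-1)N_*$, the potential $U(z)\doteq2\int\log|z-E|\,h(E)\,dE$ is $O(|z|^{-1/2})$ as $z\to\infty$ in $\mathbb C$.*

THEOREM 6. *Let $g$ be the solution of (5.1) given by Lemma 6. Then*

$$-\lim_{L\to\infty}\frac1L\log Z_L^V=\int\big(V+g-e^g+1\big)\,dN_*.\tag{5.2}$$

*There is exactly one $N_V\in\mathcal E$ such that $J(N_V)<\infty$ and*

$$\nu_V=2e^gN_*\gamma_V.\tag{5.3}$$

*For every neighborhood $G$ of $N_V$, $\mathbb P_L^V(N_L\notin G)$ tends to zero exponentially fast in $L$.*

PROOF. The map $N\mapsto\int V\,dN$ is continuous on $\mathcal E$. By part 3 of Lemma 2, $\int N_L(E)(1+E^2)^{-1}dE\le|w_L(i)|$, and so $|\int V\,dN_L|\le C|w_L(i)|$. By Theorem 3 and Varadhan's lemma, the left side of (5.2) is the infimum of $\int V\,dN+J(N)$, and $N_L$ concentrates exponentially fast under $\mathbb P_L^V$ on the set of minimizers. It remains to solve this variational problem.

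Denote the right side of (5.2) by $\mathcal F$. Since $U=g+V$ on $\mathbb R$, (2.6) gives $\mathcal F=\int(U\nu_*-2h\gamma_*)\,dE$. We claim that

$$\int(U\nu-2h\gamma)\,dE=\mathcal F\qquad\text{whenever }J(w)<\infty.\tag{5.4}$$

Both terms are integrable. Indeed, $|U|+|e^g-1|\le C(1+E^+)^{-2}$ on $\mathbb R$, and $N(E)\le C\sqrt{1+E^+}$. Also, by (4.1) with $t=-1$, the function $2(1-e^{-1})\gamma N_*$ is at most $\nu$ plus the integrand of (1.3).

Let $\eta=\gamma-\gamma_*$ and $\chi_R(z)=\chi(z/R)$, where $\chi$ is smooth, equals one for $|z|\le1$ and vanishes for $|z|\ge2$. The functions $U$ and $\eta$ are differences of continuous subharmonic functions, so they belong to $H^1_{\rm loc}$. Green's formula gives

$$2\pi\int_{\mathbb R}\chi_R\big[U(\nu-\nu_*)-2h\eta\big]\,dE=\int_{A_R}\eta\,\big(2\nabla\chi_R\cdot\nabla U+U\Delta\chi_R\big),\tag{5.5}$$

where $A_R=\{R\le|z|\le2R\}$. Outside the support of $V$ we have $U\Delta U\ge0$. Caccioppoli's inequality and Lemma 6 then give $\|\nabla U\|_{L^2(A_R)}=O(R^{-1/2})$. Hence the factor multiplying $\eta$ on the right of (5.5) has $L^2(A_R)$ norm $O(R^{-3/2})$.

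By (2.3) and Vitali's theorem, $R^{-1/2}w(Rz)\to\sqrt{-z}$ on $\mathbb H$, and the same holds for $w_*$. So $R^{-1/2}\eta(Rz)\to0$ for nonreal $z$. This convergence is bounded on $A_1$, by Lemma 1 and because $\gamma,\gamma_*\ge0$. Thus $\|\eta\|_{L^2(A_R)}=o(R^{3/2})$. Letting $R\to\infty$ in (5.5) proves (5.4).

From (4.1) and (5.4), whenever $J(N)<\infty$,

$$\int V\,dN+J(N)\ge\int(V\nu+g\nu-2h\gamma)\,dE=\mathcal F,$$

with equality exactly when (5.3) holds. Since $|g|\le C(1+|E|)^{-1/2}$, the function $\gamma_*(e^{-g}-1)$ is bounded, which is the first hypothesis of Lemma 5. Since $\ell(g)\le C(1+E^+)^{-4}$, case (a) of that lemma applies. So (5.3) has a solution with finite $J$, and by Lemma 4 it has only one. □

REMARK 2. In the terminology of the TBA, $e^gN_*$ is the occupation function and (5.3) is the dressing equation. Theorem 6 concerns ensembles that are absolutely continuous with respect to white noise in finite volume. The pure soliton ensembles of [2] and the Gibbs measures of the higher polynomial conservation laws are not of this kind, and are not covered.

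**6. Controlling the spectrum.** The rate function is also the least energy per unit length needed to steer the spectrum to a prescribed shape. For a progressively measurable process $v$ with $\mathbb E\int_0^Lv^2\,dx<\infty$, let $N_L^v$ be the counting function for the potential $\sqrt2(\dot B+v)$.

THEOREM 7. *Let $N\in\mathcal E$. If the controls $v_L$ are such that $N_L^{v_L}\to N$ in probability, then*

$$\liminf_{L\to\infty}\frac1{2L}\,\mathbb E\int_0^Lv_L^2\,dx\ge J(N).$$

*If $J(N)<\infty$, there are such controls whose cost converges to $J(N)$.*

PROOF. Let $d$ be a bounded metric for $\mathcal E$ and let $k>0$. The variational representation of Boué and Dupuis [3] states that

$$-\frac1L\log\mathbb Ee^{-Lk\,d(N_L,N)}=\inf_v\mathbb E\Big[\frac1{2L}\int_0^Lv^2\,dx+k\,d(N_L^v,N)\Big].$$

By Theorem 3 the left side converges to $\inf\{J+k\,d(\cdot,N)\}$, which increases to $J(N)$ as $k\to\infty$. Inserting $v=v_L$ proves the first assertion. For the second, let $k=k(L)\to\infty$ so slowly that the left side is at most $J(N)+o(1)$, and take controls within $1/L$ of the infimum. Their cost is at most $J(N)+o(1)$, and $\mathbb E\,d(N_L^{v_L},N)=O(1/k(L))$. □

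## APPENDIX

PROOF OF THEOREM 1. Let $\hat h(E)=\mathrm{p.v.}\int h(t)(E-t)^{-1}dt$ and $\psi\doteq2\hat h-g'$, so that $\psi(E)=O(1/|E|)$. The boundary values of $W$ from $\mathbb H$ are $\gamma_*+\hat h-i\pi\rho$. By (2.6), $\psi=2\,\mathrm{Re}\,W-\rho'/\rho$. Since $\int h\hat h\,dE=0$,

$$\Phi_g(W)=-\int g'\rho\,dE-2\int h\gamma_*\,dE=-\int h'\,dE=0.$$

Substituting (3.2) into (2.2) therefore gives

$$\Phi_g(M)=\int\psi\,d\tilde\Gamma.\tag{A.1}$$

Next let $K=W-w_*$. By (2.5), $W^2+z-W'=2w_*K+K^2-K'$. This function is continuous on $\overline{\mathbb H}$ and is $O(|z|^{-1/2})$. Its imaginary part on $\mathbb R$ is $-2\pi\rho\,\mathrm{Re}\,W+\pi\rho'=-\pi\rho\psi$. Cauchy's formula in the two half-planes yields

$$W(z)^2+z-W'(z)=\int\frac{\rho(E)\psi(E)}{z-E}\,dE,\qquad z\in\mathbb C\setminus\mathbb R.\tag{A.2}$$

**Exponential test functions.** For $t\in\mathbb C^{2n}$, with all sums running from $1$ to $2n$, let

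$$F(p)=\exp\sum t_jp_j,\qquad T=\sum t_j,\qquad a(z)=\sum\frac{t_j}{z_j-z},\qquad b=\frac a{1-a}.$$

Let $\mathcal T$ be the open convex set of $t$ with $\sup_{\mathbb R}\mathrm{Re}\,a<1$. The variable $F(M)$ is a constant multiple of $\exp\int a\,d\tilde\Gamma$, so the left side of (3.3) is analytic on $\mathcal T$. Differentiating (3.1), we get for bounded $f$ with $f(E)=O(1/|E|)$,

$$\frac{\mathbb E[F(M)\int f\,d\tilde\Gamma]}{\mathbb EF(M)}=\int fb\rho\,dE,\qquad\frac{\mathbb E[F(M)(\int f\,d\tilde\Gamma)^2]}{\mathbb EF(M)}=\Big(\int fb\rho\,dE\Big)^2+\int\frac{f^2\rho}{(1-a)^2}\,dE.$$

We have $\mathcal LF=[T^2-\sum t_j(z_j+p_j^2)]F$ and $(1-a)^{-2}\sum t_j(z_j-z)^{-2}=b'$. Using (A.1), the left side of (3.3) divided by $\mathbb EF(M)$ equals

$$T^2-\sum t_j(z_j+R_j^2)-\int b'\rho\,dE+\int b\psi\rho\,dE,\qquad R_j\doteq W(z_j)+\int\frac{b\rho}{z_j-E}\,dE.\tag{A.3}$$

Suppose that $t$ is small and that no $t_j$ vanishes. Then $1-a$ has $2n$ simple nonreal zeros $\zeta_l$, close to and distinct from the $z_j$, and

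$$b(z)=\sum\frac{s_l}{\zeta_l-z},\qquad s_l=\frac1{a'(\zeta_l)},\qquad b(z_j)=-1.$$

By (2.1), $\int\frac{\rho\,dE}{(z-E)(\zeta-E)}=\frac{W(z)-W(\zeta)}{\zeta-z}$. It follows that

$$\int b'\rho\,dE=-\sum s_lW'(\zeta_l),\qquad R_j=R(z_j),\quad\text{where }R(z)\doteq\sum\frac{s_lW(\zeta_l)}{z-\zeta_l}.$$

The rational function $(1-a)R^2$ is $O(z^{-2})$ at infinity. It has residue $t_jR_j^2$ at $z_j$ and residue $-s_lW(\zeta_l)^2$ at $\zeta_l$. Hence

$$\sum t_jR_j^2=\sum s_lW(\zeta_l)^2.$$

Comparing the coefficients of $z^{-2}$ in $b=a+a^2+O(z^{-3})$ gives

$$\sum t_jz_j-T^2=\sum s_l\zeta_l.$$

Therefore (A.3) equals

$$-\sum s_l\Big[\zeta_l+W(\zeta_l)^2-W'(\zeta_l)-\int\frac{\rho\psi}{\zeta_l-E}\,dE\Big],$$

which is zero by (A.2). By analyticity, (3.3) holds for all $t\in\mathcal T$.

**General test functions.** If $t_{n+j}=-\bar t_j$ for $j\le n$, then $a$ is purely imaginary on $\mathbb R$, so $t\in\mathcal T$. The corresponding $F$ are all the characters of $\mathbb C^n$. Fourier inversion gives (3.3) for $F\in C_c^\infty(\mathbb H_-^n)$, and mollification extends it to $C_c^2(\mathbb H_-^n)$. For general $F$, apply it to $\chi(Q/k)F$, where $\chi$ is a smooth cutoff equal to one near zero, and let $k\to\infty$. Dominated convergence applies because $Q(M)$ and $\Phi_g(M)$ have all moments. □

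PROOF OF LEMMA 6. If $|h(E)|\le C(1+|E|)^{-3/2}$, the substitution $E=|z|t$ shows that

$$\int\log|z-E|\,h(E)\,dE=\log|z|\int h\,dE+O(|z|^{-1/2}).\tag{A.4}$$

For a solution in the stated class, $h$ obeys this bound and $U=g+V$ is bounded on $\mathbb R$. So $\int h\,dE=0$ and $U=O(|z|^{-1/2})$. Furthermore,

$$\Delta U=4\pi N_*\,(e^{U-V}-1).\tag{A.5}$$

If $U_1$ and $U_2$ come from two solutions, then $(U_1-U_2)^+$ is subharmonic and vanishes at infinity, so it is zero. This proves uniqueness.

For existence, let $U_n$ minimize the strictly convex functional

$$\frac1{8\pi}\int_{|z|<n}|\nabla U|^2+\int_{-n}^nN_*\,(e^{U-V}-U)\,dE$$

over $H_0^1(\{|z|<n\})$. Truncation at $\pm\|V\|_\infty$ does not increase the functional, so $|U_n|\le\|V\|_\infty$. Hence $U_n$ solves (A.5) in the disc and is the Green potential of a bounded density on $[-n,n]$. In particular, $U_n$ is continuous on the closed disc and vanishes on its boundary, and the family $\{U_n\}$ is locally equicontinuous.

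Let $A=e^{\|V\|_\infty}$ and $S(z)=\mathrm{Re}\,[(-z)^{-1/2}+Az^{-2}]$. This function is harmonic off $[0,\infty)$, while on $(0,\infty)$ we have $S=AE^{-2}$ and $\Delta S=E^{-3/2}$. Recall that $N_*(E)\sim\sqrt E/\pi$. We can thus choose $r$ so large that $V$ is supported in $(-r,r)$ and

$$S>0,\qquad\Delta S\le4\pi A^{-1}N_*S\qquad\text{on }\{|z|\ge r\}.$$

In this region (A.5) gives $\Delta|U_n|\ge4\pi A^{-1}N_*|U_n|$ wherever $U_n\ne0$. Choose $C$ with $CS\ge\|V\|_\infty$ on $\{|z|=r\}$. Then $(|U_n|-CS)^+$ is subharmonic in $\{r<|z|<n\}$ and vanishes on the boundary. So $|U_n|\le CS$ there.

A locally uniform subsequential limit $U$ solves (A.5) on $\mathbb C$. It is $O(|z|^{-1/2})$, and it is $O(E^{-2})$ on the positive axis. Put $g=U-V$ on $\mathbb R$, so that $h=(e^g-1)N_*$ satisfies $|h|\le C(1+|E|)^{-3/2}$. The function $U(z)-2\int\log|z-E|\,h(E)\,dE$ is harmonic on $\mathbb C$, and by (A.4) it equals $-2\log|z|\int h\,dE+o(1)$ at infinity. The mean value property forces $\int h\,dE=0$, and the function then vanishes identically. This is (5.1). □
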